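\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage[colorlinks=true]{hyperref}

\title{A Uniform Mordell Theorem for Algebraic Points over Function Fields of Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}

\begin{document}

\maketitle

\tableofcontents

\section{Introduction}

Fix an algebraically closed field $k$ of characteristic $0$ and a smooth projective connected curve $B/k$ of genus $q$, with function field $K$. Consider a smooth projective geometrically connected curve $C/K$ of genus $g>1$, with Jacobian $J$. When $C$ is non-isotrivial, $C(K)$ is finite by Manin \cite{Manin} and Grauert \cite{Grauert}. The work of Dimitrov-Gao-Habegger \cite{DGH} and K\"uhne \cite{Kuhne} bounds the number of points in terms of $g$ and a rank. Yu \cite{Yu} made this bound explicit, and Yu-Yuan-Zhou \cite{YYZ} improved its dependence on the rank.

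\begin{thm}[Yu, Yu-Yuan-Zhou]
\label{known}
Assume that $C$ is non-isotrivial. Let $\alpha$ be a line bundle of degree $1$ on $C$, and put $i_\alpha(P)=P-\alpha$. If $\Gamma\subseteq J(\bar K)$ is a subgroup of finite rank $\rho$, then $\sharp(i_\alpha(C(\bar K))\cap\Gamma)$ is bounded by each of
$$(16g^2+32g+184)(20g)^\rho,$$
$$1.8\cdot10^6g^3\Big(1+\frac{5}{4\sqrt g}\Big)^\rho,\qquad 2.5\cdot10^4g^8\Big(1+\frac{3\log g}{g}\Big)^\rho.$$
\end{thm}

We prove a bound in which neither a subgroup nor a field of definition is fixed. Let $f:X\to B$ be the minimal regular model of $C$, and $\omega=\omega_{X/B}$. For $P\in C(\bar K)$, let $B_P$ be the normalization of the closure of $P$ in $X$, and $\mathrm{Ram}_P$ the ramification divisor of $B_P\to B$. The \emph{height} and the \emph{discriminant} of $P$ are
$$h(P)=\frac{\deg(\omega\vert_{B_P})}{[K(P):K]},\qquad d(P)=\frac{\deg\mathrm{Ram}_P}{[K(P):K]}+\max\{2q-2,0\}.$$
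The second formula makes sense for any finite extension of $K$. For an algebraic extension $L/K$, let $d(L)$ be its supremum over the finite subextensions.

\begin{thm}
\label{Main}
There is an absolute constant $c$ such that, for all $K$ and $C$ as above,
$$\sharp\Big\{P\in C(\bar K):d(P)<\frac{\omega^2}{cg}\Big\}\le cg.$$
In particular, let $L/K$ be an algebraic extension, possibly infinite, with $d(L)<\omega^2/(cg)$. Then every subgroup $\Gamma\subseteq J(L)$, of finite or infinite rank, satisfies
$$\sharp(i_\alpha(C(\bar K))\cap\Gamma)\le\sharp C(L)\le cg.$$
\end{thm}

For example, the maximal extension $K_S$ unramified outside a finite set $S\subseteq B$ has $d(K_S)\le\sharp S+2q$. So $C(K_S)$ is finite, with at most $cg$ elements, once $\omega^2>cg(\sharp S+2q)$. Some hypothesis of this kind is necessary. The non-isotrivial curve $y^4=x(x-1)(x-t)$ has infinitely many points over $k(t)_{\{0,1,\infty\}}$, namely the preimages of the torsion points of odd order on the Legendre curve.

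Now take $L=K$ and $C$ non-isotrivial, so that $\omega^2>0$. Then $\sharp C(K)\le cg$ unless $q\ge2$ and $\omega^2\le cg(2q-2)$. In the excluded case $f$ has at most $5cg(2q-2)$ singular fibers, by \eqref{slope} below. Caporaso \cite[Theorem 4.2]{Cap} bounds $\sharp C(K)$ in terms of $g$, $q$ and the number of singular fibers. Hence $\sharp C(K)$ is always bounded in terms of $g$ and $q$, as Lang's conjectures predict (cf.\ \cite{CHM,AV}).

Theorem \ref{Main} is a consequence of a height inequality.

\begin{thm}
\label{main}
There is an absolute constant $c'$ such that, for all $K$ and $C$ as above,
$$h(P)\le c'\,d(P)$$
for all but at most $c'g$ points $P\in C(\bar K)$.
\end{thm}

This is optimal up to the value of $c'$. A non-isotrivial hyperelliptic curve over $k(t)$ with rational Weierstrass points has $2g+2$ exceptions. If $X$ is a double cover of $\PP^1\times\PP^1$ with smooth ample branch curve, then the smooth fibers of the second projection give infinitely many points with $h(P)=d(P)>0$.

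Vojta \cite{Vojta} proved $h(P)\le(2+\varepsilon)d(P)+O_{C,\varepsilon}(1)$, and Yamanoi \cite{Yam} and McQuillan (cf.\ \cite{Gas}) lowered $2$ to $1$. These inequalities bound the height of points of bounded discriminant, but not their number. Theorem \ref{main} replaces the error term by a finite exceptional set. It therefore gives cases of the Lang-Vojta conjecture on curves in surfaces.

\begin{cor}
\label{surfaces}
\begin{itemize}
\item[(1)] If $q\ge1$, then $K_X\cdot\Xi\le(c'+1)(2g(\Xi)-2)$ for all but finitely many integral curves $\Xi\subseteq X$, where $g(\Xi)$ is the geometric genus.
\item[(2)] If $q=1$ and $K_X^2>0$, or if $q=0$ and $K_X^2>2cg$, then $X$ contains only finitely many curves of geometric genus at most $1$.
\end{itemize}
\end{cor}

Through the Albanese map, this covers every minimal surface of general type and irregularity one. Finiteness of such curves on surfaces of general type was proved by Bogomolov \cite{Bog77} when $c_1^2>c_2$ (see also Miyaoka \cite{Miy}), and by Lu \cite{Lu} in maximal Albanese dimension.

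Our constants are effective but very large, and we do not determine the best ones. We obtain nothing about the points with $h(P)\le c'd(P)$, for which one still needs Theorem \ref{known}. For $q=0$ our $d(P)$ exceeds $(2g(B_P)-2)/[K(P):K]$ by $2$. We cannot remove this shift, and so we do not reach all surfaces of general type.

The proof does not use the Jacobian. As in \cite{Grauert,Vojta}, we lift points to $\PP(\Omega_X)$. Bogomolov's theorem on logarithmic forms shows that a curve through many lifts must have large degree, or equations of large height. We then construct a curve violating this. The jet differentials of Green-Griffiths \cite{GG} place the jets of our points on a variety of dimension at most $30$. On this variety we take as coordinates the successive derivatives of some fixed functions. Their degrees grow, because $C$ is not rational. The heights of their values hardly grow, because the discriminants are small. Siegel's lemma in these coordinates produces the curve.

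We use the following conventions. Write $\kappa=2g-2$ and $h_0=\omega^2/\kappa$, and let $F$ be the fiber of $f$ over a fixed point $\infty\in B$. Line bundles are often written additively, and pull-backs are omitted. Degrees over a cover $B'\to B$ that define heights are divided by $[B':B]$. This gives the height $h_\MM$ attached to a line bundle $\MM$ on a projective model, and the Weil height $\mathrm{ht}$ of a vector over $\bar K$. Constants implied by $O$ and $\ll$ are absolute unless otherwise stated.

Recall that $\omega$ is nef, and that $f_*\omega^{\otimes j}$ is nef for $j\ge1$ \cite{Kaw}. Hence $(f_*\omega^{\otimes j})(2q\infty)$ is globally generated. Put
$$\delta=c_2(X)-\kappa(2q-2)=\sum_{v\in B}(e(X_v)+\kappa),$$
where $e$ is the Euler characteristic. Each singular fiber contributes at least $1$. Noether's formula $12\deg f_*\omega=\omega^2+\delta$ and Xiao's inequality $\omega^2\ge(4-4/g)\deg f_*\omega$ \cite{Xiao} give
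\begin{equation}
\label{slope}
0\le\delta\le5\omega^2.
\end{equation}
The Hodge index theorem is mostly used in this form: on a fibered surface, a divisor of degree $0$ on the fibers has non-positive square.

\section{Bogomolov's inequality}

This section bounds the number of lifted points on a curve. Let $\PP\to X$ be the bundle of rank one quotients of $\Omega_X$, with tautological sequence
$$0\longrightarrow\LL\longrightarrow\Omega_X\longrightarrow\xi\longrightarrow0.$$
Restriction of differentials to $B_P$ defines a lift $\tilde P\in\PP(\bar K)$ of $P$. The pull-back of $\xi$ to $B_P$ lies between $\Omega_B$ and $\Omega_{B_P}$. Therefore
\begin{equation}
\label{taut}
2q-2\le h_\xi(\tilde P)\le d(P),\qquad h_\LL(\tilde P)\ge h(P)-d(P).
\end{equation}

\begin{thm}
\label{key}
Let $T$ be a product of projective spaces over $k$, possibly a point, and put $V=\PP\times T$. Let $C'\subseteq V_{\bar K}$ be a closed integral curve dominating $C_{\bar K}$. Let $x_1,\dots,x_N$ be distinct points of $C'$ lying over lifts $\tilde P_i$ with
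$$h(P_i)\ge\max\{2d(P_i),h_0/3,1\}.$$
Let $B'\to B$ be a finite cover, and let $\Psi_0,\dots,\Psi_{\dim T}$ be sections of line bundles $\MM_0,\dots,\MM_{\dim T}$ on $V\times_BB'$. Assume that they vanish on $C'$, and that their differentials on $V_{\bar K}$ are independent at every $x_i$. Put
$$\bar h=\frac1N\sum_ih(P_i),\qquad H=4\bar h+\frac1N\sum_{i,j}\max\{h_{\MM_j}(x_i),0\}.$$
Then
$$N\bar h\le200\,H\deg(\xi+\omega)\vert_{C'}.$$
\end{thm}

Enlarge $B'$ so that $C'$ and the $x_i$ are defined over $k(B')$. Let $Y_0$ be the closure of $C'$ in $V'=V\times_BB'$. Let $Y_1$ be its normalization and $Y$ the minimal resolution of $Y_1$. The points $x_i$ give distinct sections $Q_i$ of $Y\to B'$. Intersection numbers on $Y$ and on its blow-ups are divided by $[B':B]$. Thus $F\cdot Q_i=1$, and $F\cdot\MM=\deg\MM\vert_{C'}$ for any line bundle $\MM$ on $V'$.

\begin{lem}
\label{adjunction}
We have $\sum_iQ_i^2\ge-NH$.
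\end{lem}

\begin{proof}
The scheme $V'$ is a divisor in the smooth variety $V\times B'$. So it is Gorenstein, and $\omega_{V'/B'}$ is the pull-back of $\omega_{V/B}$. Where $V'$ is smooth and the $d\Psi_j$ are independent, the Poincar\'e residue identifies $K_Y$ with $K_{V'}+\sum\MM_j$. This defines a divisor $A$ on $Y$, containing no $Q_i$, with
$$K_Y+A\sim K_{V'}+\sum_j\MM_j.$$

We claim that $A$ is effective. Work on an affine open subset of $V'$ trivializing the $\MM_j$, and let $I$ be the ideal of $Y_0$. By prime avoidance, we can add elements of $I^2$ to the $\Psi_j$ so that they form a regular sequence. This does not change the residue. Their zero scheme $W$ has $\omega_W=K_{V'}+\sum\MM_j$, and it agrees with $Y_0$ at the generic point of $Y_0$. The trace map of the finite morphism $Y_1\to W$ sends $\omega_{Y_1}$ into $\omega_W$ and extends the residue. Thus the push-forward of $A$ to $Y_1$ is effective. For a curve $\Xi$ contracted by $Y\to Y_1$, minimality gives $A\cdot\Xi=-K_Y\cdot\Xi\le0$. The negativity lemma \cite[Lemma 3.39]{KM} now proves the claim.

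Hence $A\cdot Q_i\ge0$, and
$$-Q_i^2=\omega_{Y/B'}\cdot Q_i\le h_{\omega_{V/B}}(x_i)+\sum_jh_{\MM_j}(x_i).$$
Finally $\omega_{V/B}=\omega+K_X-2\xi+K_T$. By \eqref{taut}, its height at $x_i$ is at most $2h(P_i)+2\le4h(P_i)$.
\end{proof}

Bogomolov's theorem says the following (\cite{Bog78}, \cite[Corollary 6.9]{EV}). If $\Delta$ is a simple normal crossing divisor on a smooth projective surface over $k$, then no big line bundle embeds in $\Omega^1(\log\Delta)$.

\begin{lem}
\label{log}
There are a smooth projective surface $Y'$, a birational morphism $\pi:Y'\to Y$, and an effective divisor $\Lambda$ on $Y'$ such that $\pi_*\Lambda=\sum Q_i$, $\Lambda^2\ge\sum Q_i^2$, and $\LL+\Lambda$ is not big.
\end{lem}

\begin{proof}
Choose $\pi$ so that the fractional ideal $\sum_i\OO_Y(Q_i)$ generates a line bundle $\OO(\Lambda)$ on $Y'$, and so that $\Delta=\pi^{-1}(\bigcup Q_i)$ has simple normal crossings. Then $\Lambda$ is the sum of the strict transforms $Q_i'$ and an effective exceptional divisor, and $\Lambda\ge\pi^*Q_i$ for every $i$. As a quotient of $\bigoplus\pi^*\OO(Q_i)$, the bundle $\OO(\Lambda)$ has non-negative degree on exceptional curves. So
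$$\Lambda^2\ge\sum_i\Lambda\cdot Q_i'\ge\sum_i\pi^*Q_i\cdot Q_i'=\sum_iQ_i^2.$$

Since $Y\to X$ is generically finite, the composite $\LL\to\Omega_X\to\Omega_Y$ is non-zero. Its image restricts to zero in $\Omega_{Q_i}$, because $x_i$ lies over $\tilde P_i$. In local coordinates $(t,y)$ with $Q_i=\{y=0\}$, a generator of $\LL$ therefore maps to a form $a\,dy+a'y\,dt$ with $a,a'$ regular. So $\LL(Q_i)$ maps into $\Omega_Y(\log Q_i)$. Pulling back and summing over $i$, we embed $\LL(\Lambda)$ in $\Omega_{Y'}(\log\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Put $b=\deg(\xi+\omega)\vert_{C'}$ and $\theta=bH/N$. The map $\Omega_B\to\xi$ is non-zero at $x_i$, so $0\le\xi\cdot F\le b$. If $e$ is the degree of $C'$ over $C$, it follows that $e\kappa\le b$. By \eqref{taut} and the two lemmas,
$$\xi\cdot\Lambda\le N\bar h/2,\qquad\LL\cdot\Lambda\ge N\bar h/2,\qquad\Lambda^2\ge-NH.$$
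The Hodge index theorem for $\xi-\frac{\xi\cdot F}{N}\Lambda$ gives $\xi^2\le b(\bar h+\theta)$. The tautological sequence and \eqref{slope} give
$$\LL^2+\xi^2=e(K_X^2-2c_2(X))=e(\omega^2-2\delta)\ge-9e\kappa h_0\ge-27b\bar h.$$
Take $\beta=\bar h/(2H)<1$. Since $N/H=b/\theta$, we obtain
$$(\LL+\beta\Lambda)^2\ge b\Big(\frac{\bar h^2}{4\theta}-28\bar h-\theta\Big),\qquad(\LL+\beta\Lambda)\cdot F\ge b\Big(\frac{\bar h}{2\theta}-1\Big).$$
If $\theta<\bar h/200$, both numbers are positive. Then $\LL+\beta\Lambda$ is big, and so is $\LL+\Lambda$. This contradicts Lemma \ref{log}.
\end{proof}

\section{Range of the heights}

Let $\lambda\ge2$ be a large absolute constant, to be fixed in Section \ref{final}. Call $P\in C(\bar K)$ \emph{large} if
$$h(P)\ge\lambda(d(P)+1).$$
Note that $q\le d(P)+1$. We show that almost all large points have height comparable to $h_0$.

\begin{lem}
\label{lower}
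Fewer than $\kappa$ points of $C(\bar K)$ satisfy $h(P)<h_0/3$.
\end{lem}

\begin{proof}
Take a Galois stable set of $N\ge\kappa$ points of mean height $\bar h$, and let $\Xi$ be its closure in $X$. Adjunction and the Hurwitz formula give $\Xi^2\ge-\omega\cdot\Xi=-N\bar h$. The Hodge index theorem for $\omega-\frac\kappa N\Xi$ gives $\omega^2\le2\kappa\bar h+\kappa^2\bar h/N\le3\kappa\bar h$.
\end{proof}

\begin{lem}
\label{sigma}
For some integer $0\le b\ll h_0+q+1$, the bundle $\mathrm{Sym}^8\Omega_X\otimes\omega^{-3}(bF)$ has a non-zero section $\sigma$.
\end{lem}

\begin{proof}
By Riemann-Roch and \eqref{slope}, its Euler characteristic is
$$\frac92\kappa b+O(\kappa(h_0+q+1)).$$
So it suffices to show that $H^2\ne0$ forces $b\ll h_0+q+1$. Put $A=\sum_v(X_v-X_{v,\mathrm{red}})$. Outside a finite set, $T_X$ is an extension of $-K_B-A$ by $A-\omega$. If $H^2\ne0$, then by duality
$$j(A-\omega)-(8-j)(K_B+A)+3\omega+K_X-bF$$
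is effective for some $0\le j\le8$. We intersect with the nef class $\omega$, and it remains to bound $\omega\cdot A$. A reduced curve satisfies $e\ge2\chi(\OO)$, and $X_{v,\mathrm{red}}^2\le0$. Hence $e(X_v)\ge-\omega\cdot X_{v,\mathrm{red}}$. Summing over $v$ gives $0\le\omega\cdot A\le\delta\le5\omega^2$.
\end{proof}

We fix $b$ and $\sigma$, and also view $\sigma$ as a section of $8\xi-3\omega+bF$ on $\PP$.

\begin{prop}
\label{range}
There is an absolute constant $c_1$ such that, for all sufficiently large $\lambda$, all but $O(g)$ large points satisfy
\begin{equation}
\label{typical}
\sigma(\tilde P)\ne0,\qquad h_0/3\le h(P)\le c_1h_0.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lower} we may assume $h(P)\ge h_0/3$, and then $b\ll h(P)$. If $\sigma(\tilde P)\ne0$, then
$$3h(P)\le8d(P)+b\ll h_0+h(P)/\lambda,$$
which gives the upper bound.

It remains to count the lifts on the reduced zero curve $\Xi$ of $\sigma$ in the ruled surface $\PP_{\bar K}$. On this surface $\xi$ and $\omega$ are nef, $\xi^2=\xi\cdot\omega=\kappa$, and the canonical class is $2\omega-2\xi$. So $(\xi+\omega)\cdot\Xi\le13\kappa$, and $\Xi$ has $O(g)$ components. The Hodge index theorem gives $\Xi^2\le O(g)$. Hence the arithmetic genus of $\Xi$ is at most $O(g)$, and $\Xi$ has $O(g)$ singular points. A fiber of $\PP_{\bar K}\to C_{\bar K}$ contains only one lift.

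Let $C'$ be a component dominating $C_{\bar K}$, and let $Y_0\subseteq\PP$ be the closure of its image. We apply Theorem \ref{key} to the lifts on $C'$ that are smooth points of $\Xi$, taking for $T$ a point and for $\Psi_0$ the canonical section of $\MM_0=\OO(Y_0)$. Such a lift lies on no other component of $\mathrm{div}(\sigma)$. So $h_{\MM_0}(\tilde P)\le8d(P)+b\ll h(P)$, and $H\ll\bar h$. The number of these lifts is therefore $O((\xi+\omega)\cdot C')$. Sum over $C'$.
\end{proof}

\section{Differential equations}

In this section we construct the coordinates in which Siegel's lemma will be applied.

Let $\eta$ be a non-zero regular differential on $B$ if $q\ge1$. If $q=0$, let $\eta=dt$, with its pole at $\infty$. Extend the derivation $D=d/\eta$ to $\bar K$. On $B_P$, the divisor $(\eta)_0$ of zeros of $\eta$ has degree at most $[K(P):K]\,d(P)$. We will use the following \emph{pole rule}. At a zero of $\eta$ of order $\mu\ge1$, the derivation $D$ raises pole orders by at most $2\mu$. At any other point it preserves regularity and raises pole orders by at most $1$.

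Put $\mathcal H=3\omega+2qF$, and choose sections $s_0,s_1,\dots$ of $\mathcal H$ forming a basis of $H^0(C,3K_C)$. Since $6g-6\ge2g+2$, they embed $C$ as an intersection of quadrics \cite{SD}. Put
$$u=s_1/s_0,\qquad\vartheta=s_0\,ds_1-s_1\,ds_0\in H^0(X,\Omega_X\otimes\mathcal H^{\otimes2}).$$
The image of $s_0\vartheta$ under $\Omega_X\to\omega$ is a non-zero section $\tau$ of $\mathcal N=\omega+3\mathcal H$. Let $E$ be its divisor on $C_{\bar K}$, which has degree $10\kappa$. The function $u$ is \'etale on the affine curve $U=C_{\bar K}\setminus E$.

Extend $D$ to $\OO(U)[v_1,v_2,\dots]$ by $Du=v_1$ and $Dv_j=v_{j+1}$. It raises the degree in the $v_j$ by at most $1$ and the poles of the coefficients by at most $2E$. For $P\in U$, put $v_j(P)=D^j(u(P))$. Evaluation at $P$ then commutes with $D$. Contracting the symmetric differentials $\sigma s_a$ with $D$ gives elements $y_a\in\OO(U)[v_1]$. The vector $y=(y_a)$ is proportional to $(s_a)$.

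Let $n\ge8$ be an integer and $m=4n$. Consider the map from $U\times\mathbb A^{m+1}$ to an affine space given by
$$\mathbf y=(y,Dy,\dots,D^my).$$
Its image has dimension at most $m+2$. So there are $k$-linear forms $\ell_1,\dots,\ell_{m+2}$ in $\mathbf y$ with no common zero at infinity on the projective closure of this image. They define a finite map on the affine closure. Moreover, at any point with values in a valued field in which $\bar K$ is trivially valued,
\begin{equation}
\label{noether}
\max\{1,\vert\mathbf y\vert\}=\max\{1,\vert\ell\vert\}.
\end{equation}
Here and below, vectors carry the maximum norm.

Let $\mathbf A=U\times\mathbb A^{m+1}\times\mathbb A^{m+2}$, with coordinates $v=(v_j)$ and $z=(z_i)$ on the last two factors. Put $\hat P=(P,v(P),\ell(P))\in\mathbf A$. The quotient of $\Omega_X$ given by $du\mapsto v_1$, $\eta\mapsto1$ embeds $\mathbf A$ in $V_{\bar K}$, where
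$$V=\PP\times\PP^{m+1}\times\PP^{m+2}.$$
The point $\hat P$ lies over $\tilde P$. Near $\hat P$, the image of $\mathbf A$ is the smooth hypersurface
\begin{equation}
\label{graph}
v_1s_0^2\eta-\vartheta=0.
\end{equation}
Degrees of curves in $\mathbf A$ are computed on their closures in $V_{\bar K}$, and $\deg_z$ refers to the hyperplane class of $\PP^{m+2}$. Let $R_{M,M'}$ be the space of polynomials of degree at most $M$ in $v$ and at most $M'$ in $z$, with coefficients in $H^0(C_{\bar K},ME)$. Write $R_M=R_{M,M}$.

\begin{thm}
\label{coordinates}
There is an absolute constant $c_2$ with the following property. Assume that $\lambda$ is sufficiently large in terms of $n$. Then every large point $P\in U$ satisfying \eqref{typical} has
\begin{equation}
\label{heights}
\mathrm{ht}(1,\ell(P))\le c_2h_0,\qquad h_{\mathcal N}(P)+\mathrm{ht}(1,v(P))\ll_nh_0.
\end{equation}
With $O(g)$ exceptions, the corresponding points $\hat P$ lie in one of $O(1)$ subsets $Z^*\subseteq\mathbf A$ such that
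\begin{itemize}
\item[(1)] $Z^*$ is open in the common zero set of some elements of $R_{O_n(1)}$;
\item[(2)] $\dim Z^*\le30$, and $z:Z^*\to\mathbb A^{m+2}$ has finite fibers;
\item[(3)] every integral curve $C'\subseteq Z^*$ dominating $U$ satisfies
$$\deg_zC'\ge g,\qquad\deg(\xi+\omega)\vert_{C'}\le\frac4n\deg_zC'.$$
\end{itemize}
\end{thm}

It is essential that $c_2$ does not depend on $n$. The first lemma is a uniform version of the computation of Green and Griffiths.

\begin{lem}
\label{ode}
If $\lambda$ is sufficiently large, there is a non-zero $\Phi\in\OO(U)[v_1,\dots,v_{30}]$, lying in $R_{O(1)}$, which vanishes at every large point of $U$ satisfying \eqref{typical}.
\end{lem}

\begin{proof}
We may assume that such a point exists, so $q+1\ll h_0/\lambda$. Let $\mathcal E_w$ be the bundle of Green-Griffiths jet differentials of order $30$ and weight $w$ on $X$, and let $\rho_w$ be its rank. It is filtered with quotients $\bigotimes_{j\le30}\mathrm{Sym}^{l_j}\Omega_X$, where $\sum jl_j=w$ \cite{GG}. If $a,a'$ are the Chern roots of $\Omega_X$, then those of $\mathcal E_w$ are $pa+p'a'$, where
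$$p=\sum l_j,\qquad p'=\sum l'_j,\qquad l_j,l_j'\ge0,\qquad\sum j(l_j+l_j')=w.$$
By symmetry,
$$\sum(pa+p'a')^2=\sum\big(p^2K_X^2-2(p^2-pp')c_2(X)\big).$$
As $w\to\infty$, the vectors $(jl_j/w,jl_j'/w)$ equidistribute in a simplex. On it, the mean square of a coordinate is twice the mean product of two distinct coordinates. So the means of $p^2$ and $pp'$ are asymptotically a positive constant times $w^2(S_1^2+S_2)$ and $w^2S_1^2$, where $S_i=\sum_{j\le30}j^{-i}$. Riemann-Roch gives
$$\chi(\mathcal E_w\otimes\omega^3)=\gamma\rho_ww^2\big((S_1^2+S_2+o(1))\omega^2-(2S_2+o(1))\delta\big)+O_w(\kappa(q+1)),$$
where $\gamma>0$ is absolute and the terms $o(1)$ depend only on $w$. We have $S_1^2>15.9>9S_2$. By \eqref{slope}, $\chi(\mathcal E_w\otimes\omega^3)\gg\rho_ww^2\omega^2$ when $w$ is large and $\lambda$ is large in terms of $w$.

On $C$, the bundle $\mathcal E_w\otimes\omega^3$ is filtered by line bundles $jK_C$ with $3\le j\le w+3$. So it has $h^1=0$ and $h^0\le\rho_w(w+3)\kappa$ there. In particular its $R^1f_*$ is torsion, and $H^2$ vanishes on $X$ for all its twists by $F$. Thus there is an absolute $\varepsilon>0$ such that $\mathcal E_w\otimes\omega^3(-\lfloor\varepsilon wh_0\rfloor F)$ has a non-zero section.

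For $\phi\in sk[s]$, evaluate this section on the jet of $X$ given on functions by
$$x\longmapsto\sum_j\frac{D^jx}{j!}\phi(s)^j\bmod s^{31},$$
and divide by $s_0$. The result is an element $\Phi$ of $\OO(U)[v_1,\dots,v_{30}]$ lying in $R_{O_w(1)}$. As $\phi$ varies, these jets are Zariski dense in the jet space of $X$. So we can choose $\phi$ with $\Phi\ne0$. By the pole rule, $s_0\Phi$ restricts to a rational section of $3\omega-\lfloor\varepsilon wh_0\rfloor F$ on $B_P$ with poles at most $2w(\eta)_0$. If it is non-zero, then
$$\varepsilon wh_0\le3h(P)+2wd(P)+1\le3c_1h_0+2wc_1h_0/\lambda.$$
This fails if we fix a large $w>4c_1/\varepsilon$ and then take $\lambda$ large.
\end{proof}

The second lemma is a truncated form of the fact that a non-archimedean disc maps into a single residue class of a curve of positive genus with good reduction (cf.\ \cite[\S4.5]{Ber}). For a quadric $G$ over $K$, put $G_s=\sum_{j\le m}s^jD^jG/j!$, where $D$ acts on the coefficients.

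\begin{lem}
\label{growth}
Let $\Omega\supseteq\bar K$ be an algebraically closed field with a non-archimedean absolute value that is trivial on $\bar K$. Let $Y(s)=\sum_{j\le m}Y_js^j$ be a vector of polynomials over $\Omega$ with $Y_0\ne0$. Assume that $G_s(Y(s))\equiv0\bmod s^{m+1}$ for every quadric $G$ containing $C$. Put $\mu=\vert Y_0\wedge Y_1\vert/\vert Y_0\vert^2$. Then
$$\max_{j\le m}\vert Y_j\vert\ge\max\{1,\mu\}^n\vert Y_0\vert.$$
\end{lem}

\begin{proof}
Suppose not, so that $\mu>1$. Denote the entries of $Y(s)$ by $p_a(s)$. After scaling and renumbering, $\vert Y_0\vert=1$, $p_0(0)=1$, and $\vert Y_j\vert\le\mu^n$ for all $j$. Put $\phi_a=p_a/p_0-p_a(0)$. Then $\max_a\vert\phi_a'(0)\vert=\mu$.

We work with the variable $w=1/s$, and write $p_0=\prod_i(1-w_i/w)$. For a closed disc $\mathbb D$ of radius $r$ in the $w$-line, let $\vert\cdot\vert_{\mathbb D}$ be its Gauss norm on $\Omega(w)$. The sum of the residues of $\phi_a\,dw$ in $\mathbb D$ has absolute value at most $r\vert\phi_a\vert_{\mathbb D}$, as one sees from the Laurent expansion on a thin annulus around $\mathbb D$. The sum of all its finite residues is $\phi_a'(0)$. The poles are covered by the disc $\vert w\vert\le\mu$ and the discs $\vert w-w_i\vert\le1$ with $\vert w_i\vert>\mu$, and any two of these discs are equal or disjoint. So one of them has $\max_a\vert\phi_a\vert_{\mathbb D}\ge1$.

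Now increase the radius of this disc. The function $\max_a\vert\phi_a\vert_{\mathbb D}$ is continuous and piecewise monomial in the radius, and it tends to $0$. Let $\mathbb D$ be the largest concentric disc on which it equals $1$. Its radius $r$ lies in $\vert\Omega^\times\vert$, and
$$r\ge1,\qquad\vert w\vert_{\mathbb D}\ge\mu,\qquad\vert Y\vert_{\mathbb D}=\vert p_0\vert_{\mathbb D}.$$
The reduction of some $\phi_a$ on $\mathbb D$ is a non-zero rational function vanishing at infinity. Thus the reduction of $Y/p_0$ is a non-constant map from the projective line over the residue field.

The factor $\vert1-w_i/w\vert_{\mathbb D}$ equals $1$ if $\vert w_i\vert<\vert w\vert_{\mathbb D}$. Otherwise it is at least $r/\vert w\vert_{\mathbb D}\ge1/\vert w_i\vert$. By Gauss's lemma,
$$\vert p_0\vert_{\mathbb D}\ge\prod_i\max\{1,\vert w_i\vert\}^{-1}\ge\mu^{-n}.$$
Since $\vert s\vert_{\mathbb D}\le1/\mu$ and $m=4n$, we have
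$$\vert G_s(Y)\vert_{\mathbb D}\le\mu^{2n-m-1}<\vert Y\vert_{\mathbb D}^2,\qquad\vert G_s(Y)-G(Y)\vert_{\mathbb D}<\vert Y\vert_{\mathbb D}^2.$$
So the reduced map takes values in $C$. This is impossible, because $g>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{coordinates}]
The functions $y_a(P)$ on $B_P$ have poles at most $(b+2q)\infty+8(\eta)_0$. By the pole rule, all entries of $\mathbf y(P)$ and $\ell(P)$ have poles at most
$$(b+2q+m)\infty+(2m+8)(\eta)_0.$$
Since $q\le d(P)+1\le c_1h_0/\lambda$ and $b\ll h_0$, the first bound in \eqref{heights} holds once $\lambda\ge m$. The second follows from the pole rule and $\mathrm{ht}(1,u(P))\le h_{\mathcal H}(P)\ll h_0$.

Discard the $O(g)$ points at which all coefficients of the polynomial $\Phi$ of Lemma \ref{ode} vanish. For any other $P$, let $p$ be the least index such that $\Phi$ becomes the zero polynomial after substituting $P,v_1(P),\dots,v_p(P)$. Then $1\le p\le30$. Take the coefficient in $\Phi$ of a suitable monomial in $v_{p+1},\dots,v_{30}$, and differentiate it a suitable number of times in $v_p$. This gives $\Psi\in\OO(U)[v_1,\dots,v_p]$ which vanishes at $\hat P$, while $\partial\Psi/\partial v_p$ does not. Only $O(1)$ pairs $(p,\Psi)$ occur. For each of them define $Z^*$ by
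$$D^j\Psi=0\quad(0\le j\le m+1-p),\qquad z=\ell,\qquad y_0\frac{\partial\Psi}{\partial v_p}\ne0.$$
Then (1) holds.

For $j\ge1$, the equation $D^j\Psi=0$ determines $v_{p+j}$ from the earlier variables. So $Z^*$ has finite fibers over $U\times\mathbb A^{p-1}$, and $\dim Z^*\le30$. Where $y_0\ne0$, the vector $\mathbf y$ determines the point of $U$, and it determines $v_1,\dots,v_m$ because $u=y_1/y_0$. As $m\ge30$, it is injective on $Z^*$. This proves (2).

For (3), put $Y_j=D^jy/j!$, viewed as a vector over $\bar K(C')$. Taylor expansion of the identities $G(y)=0$ shows that Lemma \ref{growth} applies at every place $x$ of $\bar K(C')/\bar K$. There $\mu_x=\max_a\vert D(s_a/s_{a'})\vert_x$, where $a'$ is chosen so that all $s_a/s_{a'}$ are regular at $x$. The forms $\eta$ and $d(s_a/s_{a'})$ generate $\Omega_X$ at the image of $x$. Therefore
$$\sum_x\log\max\{1,\mu_x\}=\deg\xi\vert_{C'},\qquad\sum_x\log\vert Y_0\vert_x=3\deg\omega\vert_{C'}.$$
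By \eqref{noether} and Lemma \ref{growth},
$$\deg_zC'\ge n\deg\xi\vert_{C'}+3\deg\omega\vert_{C'}.$$
Also $g\le3\deg\omega\vert_{C'}\le8\deg\xi\vert_{C'}$, since $\sigma$ does not vanish identically on $C'$. Both assertions of (3) follow.
\end{proof}

\section{Proof of the main theorem}
\label{final}

We first derive the results of the introduction from the following count.

\begin{prop}
\label{count}
For a suitable absolute constant $\lambda$, there are $O(g)$ large points.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Consider a finite set of points with $h(P)>2\lambda d(P)$. Those with $d(P)\ge1$ are large. This covers all points if $q\ge2$, and all points outside $C(K)$ if $q=0$. For points of $C(K)$ with $q=0$, we pull back by a map $\PP^1\to\PP^1$ of degree $e$ which is unramified over the singular fibers. For $q=1$, we pull back by an isogeny of degree $e$. In both cases $h(P)$ and $d(P)$ are multiplied by $e$, so the points become large when $e$ is big enough. Now apply Proposition \ref{count}.
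\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Take $c=6c'+2$. If $d(P)<\omega^2/(cg)$ and $h(P)\ge h_0/3$, then $h(P)>c'd(P)$. So the first assertion follows from Theorem \ref{main} and Lemma \ref{lower}. If $i_\alpha(P)\in J(L)$, then $P\in C(L)$, and every $P\in C(L)$ has $d(P)\le d(L)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{surfaces}]
All but finitely many vertical curves are smooth fibers, so we need only consider the closures of points $P$. If $q\ge1$, then $[K(P):K]\,d(P)=2g(B_P)-2$ and $h_{K_X}(P)\le h(P)+d(P)$. So (1) follows from Theorem \ref{main}. If $g(B_P)\le1$, then $d(P)=0$ for $q=1$ and $d(P)\le2$ for $q=0$. Since $\omega^2\ge K_X^2$ in these cases, (2) follows from Theorem \ref{Main}.
\end{proof}

The proof of Proposition \ref{count} uses an absolute Siegel lemma, in the spirit of Zhang \cite{Zhang} and Roy-Thunder \cite{RT}.

\begin{lem}
\label{siegel}
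Let $I\subseteq\bar K^l$ be defined by $N$ linear forms of height at most $a$, and let $a'>0$. The Zariski closure of $\{0\}\cup\{x\in I\setminus\{0\}:\mathrm{ht}(x)\le a'\}$ has codimension at most $Na/a'$ in $I$.
\end{lem}

\begin{proof}
The closure is a cone, say of codimension $j>0$. Cutting $I$ by general hyperplanes defined over $k$, we get a subspace $I'$ of dimension $j$ whose non-zero vectors all have height greater than $a'$. Over a cover $B'$, it extends to a bundle $\mathcal I'$. This is the kernel of a map from a trivial bundle to a sum of $N$ line bundles of normalized degree between $0$ and $a$. So the normalized degree of $\mathcal I'$ is at least $-Na$. On the bundle of lines in $\mathcal I'$, the class $\OO(1)-a'F$ is nef. Its top self-intersection $-\deg\mathcal I'-ja'$ is therefore non-negative.
\end{proof}

We now fix the parameters. Put $c_3=4\cdot3^{29}\cdot30!$. Choose an integer $n>\max\{8,10^6c_2c_3\}$, and then choose $\lambda$ so that Proposition \ref{range} and Theorem \ref{coordinates} hold. Put $\nu=2m+3$, so that $\mathbf A=U\times\mathbb A^\nu$. All these numbers are absolute.

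For $M\ge1$, division by $\tau^M$ gives a surjection
$$H^0(X,M\mathcal N)\otimes_kk[v]_{\le M}\otimes_kk[z]_{\le M'}\otimes_k\bar K\longrightarrow R_{M,M'}.$$
We call the source the \emph{coefficient space}. An element of $R_{M,M'}$ has \emph{height at most $a$} if it comes from a coefficient vector of height at most $a$. By \eqref{heights}, evaluation at $\hat P$ is a linear form on the coefficient space of height at most
\begin{equation}
\label{evaluation}
c_2M'h_0+O(Mh_0).
\end{equation}
An element of height at most $a$ defines a section of a line bundle $\MM$ on some $V\times_BB'$, and $h_\MM(\hat P)$ is at most $a$ plus the quantity \eqref{evaluation}.

We use B\'ezout's inequality in the following form \cite[\S12.2]{Fulton}. On a projective variety of dimension $r$, the number of isolated common zeros of sections of $r$ globally generated line bundles is at most their intersection number. On $C\times\PP^{m+1}\times\PP^{m+2}$, the top intersection numbers of $E$ and the two hyperplane classes are $O(g)$.

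Let $\Sigma$ be a non-empty finite set of points $\hat P$ as in Theorem \ref{coordinates}, all lying in one $Z^*$. A \emph{frame of level $M_0$} for $\Sigma$ consists of the following data:
\begin{itemize}
\item elements $G_1,\dots,G_l\in R_{M_0}$ of height at most $M_0h_0$;
\item an irreducible component $Z$ of their zero set in $\mathbf A$, containing $\Sigma$;
\item an $l\times l$ minor of $\partial(G_1,\dots,G_l)/\partial(v,z)$ which vanishes nowhere on $\Sigma$.
\end{itemize}
Then $Z$ has dimension $\nu+1-l$, and it is smooth over $U$ at the points of $\Sigma$. In the next two lemmas, implied constants may depend on $M_0$.

\begin{lem}
\label{equation}
For every $M_0$ there is an $M_2$ with the following property. For any frame of level $M_0$, some element of $R_{M_2}$ vanishes on $\Sigma$ but not on $Z$.
\end{lem}

\begin{proof}
Let $M$ be large in terms of $M_0$, and suppose that the assertion fails for $M_2=2M$. Then the equations of $Z^*$ vanish on $Z$. So $Z\cap Z^*$ is open in $Z$ and contains $\Sigma$. In particular $r=\dim Z\le30$, and $z$ is generically finite on $Z$.

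\emph{Step 1. We find many independent points.} Let $\bar Z$ be the closure of $Z$ in $C\times\PP^{m+1}\times\PP^{m+2}$. By B\'ezout, its intersection numbers with $E$ and the hyperplane classes are $O(g)$. Let $\Delta$ be its degree for the hyperplane class of $\PP^{m+2}$. Cutting by $r-1$ general hyperplanes in $z$ gives a curve with a component dominating $U$. So $g\le\Delta\ll g$, by Theorem \ref{coordinates}(3).

General linear forms $t_1,\dots,t_r$ in $z$ define a map $Z\to\mathbb A^r$ of degree $\Delta$. The $\Delta$ points of a general fiber are isolated common zeros of the $G_i$ and $r$ linear equations. So $O(1)$ of them lie over any given point of $U$. Hence $R_{M_1}$ restricts onto the space of all functions on this fiber, for some $M_1=O(1)$: the space $H^0(M_1E)$ interpolates on the $O(g)$ images in $U$, and polynomials of bounded degree interpolate over each image. It follows that $R_{M_1}$ contains a basis of $\bar K(Z)$ over $\bar K(t_1,\dots,t_r)$. Thus
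$$N:=\dim(R_{M_1,M_1+M}\vert_Z)\ge\Delta\binom{M+r}{r}\ge\frac{\Delta M^r}{r!}.$$
We may assume $M>2M_1$. By our supposition, this space injects into the functions on $\Sigma$. So there are $x_1,\dots,x_N\in\Sigma$ and $\psi_1,\dots,\psi_N\in R_{M_1,M_1+M}$ with $\psi_i(x_j)=\delta_{ij}$.

\emph{Step 2. We find equations of small height.} In the coefficient space of $R_{2M_1+1,3M}$, let $I$ be the subspace vanishing at $x_1,\dots,x_N$. Taking differentials gives a linear map
$$I\longrightarrow\bigoplus_{i=1}^NT^*_{x_i}Z.$$
It is surjective, as one sees from the products of $\psi_i^2$ with elements of $R_1$ vanishing at $x_i$. For large $M$, the quantity \eqref{evaluation} for this space is at most $a=4c_2Mh_0$. By Lemma \ref{siegel}, vectors of height at most $2a$ are dense in some irreducible subvariety of $I$ of codimension at most $N/2$. By surjectivity, this subvariety fails to dominate $T^*_{x_i}Z$ for at most $N/2$ indices $i$. Call the other $x_i$ \emph{good}. We can choose successively $\Psi_1,\dots,\Psi_{r-1}\in I$, of height at most $2a$, whose differentials on $Z$ are independent at all good points.

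\emph{Step 3. We apply Theorem \ref{key}.} The scheme $Z\cap\{\Psi_1=\dots=\Psi_{r-1}=0\}$ is a smooth curve at each good point. By B\'ezout on $\bar Z$, its components $C'$ through the good points satisfy
$$\sum_{C'}\deg_zC'\le\Delta(3M)^{r-1}+O(gM^{r-2})\le2\Delta(3M)^{r-1}.$$
Each has $\deg_zC'\ge1$, by Theorem \ref{coordinates}(2). So one of them contains
$$N'\ge\frac M{c_3}\deg_zC'$$
good points. For large $M$ we have $N'\ge2$. Since $\Sigma$ injects into $U$, this $C'$ dominates $U$.

Apply Theorem \ref{key} to the closure of $C'$ in $V_{\bar K}$, with the $\nu+1$ equations $G_1,\dots,G_l$, $\Psi_1,\dots,\Psi_{r-1}$ and \eqref{graph}. The $G_i$ and \eqref{graph} contribute $O(h_0)$ to $H$, and each $\Psi_j$ contributes at most $3a$. So for large $M$,
$$H\le29\cdot12c_2Mh_0+O(h_0)\le400c_2Mh_0.$$
Together with Theorem \ref{coordinates}(3), we get
$$\frac M{c_3}\deg_zC'\cdot\frac{h_0}3\le200\cdot400c_2Mh_0\cdot\frac4n\deg_zC'.$$
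Here $h_0>0$ by \eqref{typical}. Hence $n\le960000\,c_2c_3$, contrary to the choice of $n$.
\end{proof}

\begin{lem}
\label{descent}
Suppose that $\Sigma$ has a frame of level $M_0$ with $l$ equations. After removing $O(g)$ points, $\Sigma$ is a union of $O(1)$ subsets, each having a frame of level $O(1)$ with $l+1$ equations.
\end{lem}

\begin{proof}
Lemma \ref{equation} gives an element of $R_{M_2}$ vanishing on $\Sigma$ but not on $Z$. Its products with $H^0(E)$ restrict to a space of dimension at least $g$ on $Z$. In the coefficient space of $R_{M_2+1}$, let $I$ be the subspace vanishing on $\Sigma$. The vectors vanishing on $Z$ thus have codimension at least $g$ in $I$. On the other hand, $I$ is defined by at most $\dim R_{M_2+1}=O(g)$ evaluations, each of height $O(h_0)$. By Lemma \ref{siegel}, some $\Psi\in R_{M_2+1}$ of height $O(h_0)$ vanishes on $\Sigma$ but not on $Z$.

For $x\in\Sigma$, let $Z_x$ be the component through $x$ of the fiber of $Z\to U$. It has dimension $\nu-l$ and degree $O(1)$, and it is smooth at $x$. The $Z_x$ are distinct, because $\Sigma$ injects into $U$. If $\Psi$ vanishes on $Z_x$, then $Z_x$ is a component of $\{G_1=\dots=G_l=\Psi=0\}$. Cutting by $\nu-l$ general hyperplanes and applying B\'ezout, we see that this happens for $O(g)$ points. Remove them. At each remaining $x$, the function $\Psi\vert_{Z_x}$ vanishes to some order $e$ with $1\le e\ll1$.

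Rename the coordinates $(v,z)$ as $t_1,\dots,t_\nu$, so that the minor of the frame involves $t_1,\dots,t_l$. For $j>l$, define the derivation
$$\partial_j\phi=\det\frac{\partial(G_1,\dots,G_l,\phi)}{\partial(t_1,\dots,t_l,t_j)}.$$
These derivations form a basis of the tangent bundle of $Z_x$ near $x$. So there are indices $j_1,\dots,j_e$ such that $G_{l+1}=\partial_{j_2}\cdots\partial_{j_e}\Psi$ vanishes at $x$, while the minor $\partial_{j_1}G_{l+1}$ does not. The determinant is a multilinear operation on coefficient vectors, defined over $k$. Hence $G_{l+1}$ lies in $R_{O(1)}$ and has height $O(h_0)$.

There are $O(1)$ choices for the indices. For each choice, the component of $\{G_1=\dots=G_{l+1}=0\}$ through $x$ dominates $U$. By B\'ezout on the generic fiber over $U$, there are $O(1)$ such components. Partition the points according to the indices and the component.
\end{proof}

\begin{proof}[Proof of Proposition \ref{count}]
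By Proposition \ref{range} and Theorem \ref{coordinates}, and since $\deg E=O(g)$, it suffices to bound $\sharp\Sigma$ for $\Sigma$ as above. Such a set has a frame of level $1$ with $l=0$ and $Z=\mathbf A$. Apply Lemma \ref{descent} repeatedly. No frame has more than $\nu$ equations, so no point is left after $\nu+1$ steps. Since $\nu$ is absolute, all levels and all numbers of subsets that occur are bounded by absolute constants. Therefore $\sharp\Sigma=O(g)$.
\end{proof}

\begin{thebibliography}{CHM97}

\bibitem[AV96]{AV} D. Abramovich and J. F. Voloch. Lang's conjectures, fibered powers, and uniformity. \emph{New York J. Math.} 2 (1996), 20--34.

\bibitem[Ber90]{Ber} V. G. Berkovich. \emph{Spectral Theory and Analytic Geometry over Non-Archimedean Fields}. Amer. Math. Soc., 1990.

\bibitem[Bog77]{Bog77} F. A. Bogomolov. Families of curves on a surface of general type. \emph{Dokl. Akad. Nauk SSSR} 236 (1977), 1041--1044.

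\bibitem[Bog78]{Bog78} F. A. Bogomolov. Holomorphic tensors and vector bundles on projective varieties. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 42 (1978), 1227--1287.

\bibitem[Cap02]{Cap} L. Caporaso. On certain uniformity properties of curves over function fields. \emph{Compositio Math.} 130 (2002), 1--19.

\bibitem[CHM97]{CHM} L. Caporaso, J. Harris and B. Mazur. Uniformity of rational points. \emph{J. Amer. Math. Soc.} 10 (1997), 1--35.

\bibitem[DGH21]{DGH} V. Dimitrov, Z. Gao and P. Habegger. Uniformity in Mordell-Lang for curves. \emph{Ann. of Math.} 194 (2021), 237--298.

\bibitem[EV92]{EV} H. Esnault and E. Viehweg. \emph{Lectures on Vanishing Theorems}. Birkh\"auser, 1992.

\bibitem[Ful98]{Fulton} W. Fulton. \emph{Intersection Theory}, second edition. Springer, 1998.

\bibitem[Gas09]{Gas} C. Gasbarri. The strong $abc$ conjecture over function fields (after McQuillan and Yamanoi). \emph{Ast\'erisque} 326 (2009), 219--256.

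\bibitem[GG80]{GG} M. Green and P. Griffiths. Two applications of algebraic geometry to entire holomorphic mappings. In \emph{The Chern Symposium 1979}, Springer, 1980, 41--74.

\bibitem[Gra65]{Grauert} H. Grauert. Mordells Vermutung \"uber rationale Punkte auf algebraischen Kurven und Funktionenk\"orper. \emph{Publ. Math. IH\'ES} 25 (1965), 131--149.

\bibitem[Kaw82]{Kaw} Y. Kawamata. Kodaira dimension of algebraic fiber spaces over curves. \emph{Invent. Math.} 66 (1982), 57--71.

\bibitem[KM98]{KM} J. Koll\'ar and S. Mori. \emph{Birational Geometry of Algebraic Varieties}. Cambridge Univ. Press, 1998.

\bibitem[K\"uh21]{Kuhne} L. K\"uhne. Equidistribution in families of abelian varieties and uniformity. arXiv:2101.10272.

\bibitem[Lu10]{Lu} S. S. Y. Lu. On surfaces of general type with maximal Albanese dimension. \emph{J. Reine Angew. Math.} 641 (2010), 163--175.

\bibitem[Man63]{Manin} Yu. I. Manin. Rational points on algebraic curves over function fields. \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 27 (1963), 1395--1440.

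\bibitem[Miy08]{Miy} Y. Miyaoka. The orbibundle Miyaoka-Yau-Sakai inequality and an effective Bogomolov-McQuillan theorem. \emph{Publ. Res. Inst. Math. Sci.} 44 (2008), 403--417.

\bibitem[RT96]{RT} D. Roy and J. L. Thunder. An absolute Siegel's lemma. \emph{J. Reine Angew. Math.} 476 (1996), 1--26.

\bibitem[SD72]{SD} B. Saint-Donat. Sur les \'equations d\'efinissant une courbe alg\'ebrique. \emph{C. R. Acad. Sci. Paris S\'er. A} 274 (1972), 324--327.

\bibitem[Voj91]{Vojta} P. Vojta. On algebraic points on curves. \emph{Compositio Math.} 78 (1991), 29--36.

\bibitem[Xia87]{Xiao} G. Xiao. Fibered algebraic surfaces with low slope. \emph{Math. Ann.} 276 (1987), 449--466.

\bibitem[Yam04]{Yam} K. Yamanoi. The second main theorem for small functions and related problems. \emph{Acta Math.} 192 (2004), 225--294.

\bibitem[Yu23]{Yu} J. Yu. An explicit uniform Mordell conjecture over function fields of characteristic zero. arXiv:2307.02101.

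\bibitem[YYZ26]{YYZ} J. Yu, X. Yuan and S. Zhou. Quantitativity on the number of rational points in the Mordell conjecture. arXiv:2602.01820.

\bibitem[Zha95]{Zhang} S. Zhang. Positive line bundles on arithmetic varieties. \emph{J. Amer. Math. Soc.} 8 (1995), 187--221.

\end{thebibliography}

\end{document}
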